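# Regularity of all sets of reals from Turing invariant sets and from Turing determinacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamel, Horowitz and Shelah proved that if all Turing invariant sets of reals have the perfect set property, then all sets of reals do. They asked whether the same holds for other regularity properties, and whether Turing determinacy implies their hypothesis. We prove the transfer theorem for Lebesgue measurability and the Baire property, for every countable analytic equivalence relation, assuming only that each invariant set has one regular section. We deduce in ZF that Turing determinacy implies that every set of reals is Lebesgue measurable, has the Baire property and has the perfect set property.

## 1. Introduction

Reals are elements of $\mathcal C=2^\omega$, which carries the coin-tossing measure $\lambda$. *Turing determinacy* (TD) says that every Turing invariant set contains or is disjoint from a cone $\{x:x\ge_T z\}$. We write $\mathrm{CC}_{\mathbb R}$ and $\mathrm{DC}_{\mathbb R}$ for countable and dependent choice for reals. An equivalence relation is *countable* if all its classes are.

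### Previous results

Hamel, Horowitz and Shelah [HHS] proved in ZF+DC that the perfect set property for Turing invariant sets implies it for all sets. Yu extended this to countable analytic equivalence relations, using only countable choice [HHS, §3], [LB, §10]. Question 2 of [HHS] asks for the same transfer for other regularity properties, such as measurability. Questions 3 and 4 ask whether TD implies regularity properties. For the perfect set property this question goes back to Sami [Sa].

The following was known about TD.

- Woodin proved that TD implies AD under $V=L(\mathbb R)+\mathrm{DC}_{\mathbb R}$.
- Sami [Sa] proved that under TD every uncountable set of reals has size continuum. He also showed that TD+$\mathrm{DC}_{\mathbb R}$ gives the perfect set property if there is no Bernstein set (see [PWY]).
- Peng and Yu [PY] proved in ZF that TD implies $\mathrm{CC}_{\mathbb R}$.
- Peng, Wu and Yu [PWY], crediting Woodin, derived measurability, the Baire property and the perfect set property from *strong* Turing determinacy: every set cofinal in the Turing degrees contains a pointed perfect set. They describe the problem for TD itself, even with DC, as long-standing.

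### New results

**Theorem 1** (ZF+$\mathrm{DC}_{\mathbb R}$). *Let $E$ be a countable analytic equivalence relation on $\mathcal C$. Let $\Gamma$ be Lebesgue measurability, the Baire property, or the perfect set property. If all $E$-invariant sets have $\Gamma$, then all sets of reals have $\Gamma$.*

The first two cases are new. The third is the known theorem, for which Proposition 4.3 identifies exactly the analytic relations that work. The new cases follow from a stronger statement. Write $S_z=\{r:z\oplus r\in S\}$.

**Theorem 2** (ZF+$\mathrm{DC}_{\mathbb R}$). *Let $E$ be a countable analytic equivalence relation on $\mathcal C$, and let $\Gamma$ be Lebesgue measurability or the Baire property. If some set $B$ fails $\Gamma$, then there is an $E$-invariant set $S$ such that $S_z$ fails $\Gamma$ for **every** $z$. The set $S$ is a countable union of countable intersections of Borel preimages of $B$.*

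Such an $S$ and its complement both meet every cone. This leads to our main result, which assumes no choice.

**Theorem 3** (ZF+TD).

1. *Every set of reals is Lebesgue measurable and has the Baire property.*
2. *Every set of reals has the perfect set property.*
3. *Every relation $R\subseteq\mathcal C\times\mathcal C$ with domain $\mathcal C$ has a continuous uniformization on a dense $G_\delta$ set.*

This answers Question 4 of [HHS], and Questions 2 and 3 for the three classical regularity properties. We do not decide whether TD implies AD or strong Turing determinacy.

Yu [Yu, §1] proved the following conclusion from ZF+$\mathrm{CC}_{\mathbb R}$ together with statements (2) and (3). Lutz and Siskind [LS] first proved it from AD+$\mathrm{DC}_{\mathbb R}$, for maps induced by functions on the reals.

**Corollary 4** (ZF+TD). *Every order-preserving map on the Turing degrees is constant on a cone or above the identity on a cone.*

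### Method and credits

We attach a real label to each ordered pair of equivalent points. Within each set $\{z\oplus r:r\in\mathcal C\}$, the outgoing labels will be sufficiently independent, and so will the incoming labels. Given an irregular set $A$, we then find points with all outgoing labels in $A$, and points with all incoming labels outside $A$. Points of these two kinds cannot be equivalent.

The labels are built by alternating moves of the two endpoints. This was suggested by the Banach–Mazur game, Martin's measure game [Mt] and Marks's games on Borel graphs [Mk]. Lemma 3.2 adapts the push–relabel algorithm [GT]. Lemma 4.1 is a relative of the product theorems of Ionescu Tulcea and Oxtoby. The use of jump inversion and lowness in §§5–6 follows [Sa], [PY], [PWY] and [TZ].

## 2. Conventions

We work in ZF+$\mathrm{CC}_{\mathbb R}$. This choice principle follows from $\mathrm{DC}_{\mathbb R}$, and from TD by [PY]. It implies that Borel and analytic sets have real codes, and that the countable, meager and null sets of reals form σ-ideals. The classical theorems on Borel and analytic sets quoted from [Ke] and [FM] remain available. Where the usual proof uses more choice, one applies the theorem in $L[p]$, for a code $p$ of the data, and uses Shoenfield absoluteness.

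We treat measure and category together. *Small* means either null throughout or meager throughout. Accordingly, *regular* means measurable or having the Baire property, and *almost all* means all outside a small set. These notions apply to each $\mathcal C^m$; the one-point space $\mathcal C^0$ is not small. "Fubini" also refers to the Kuratowski–Ulam theorem.

For a Borel set in a product, the set of parameters with small section is Borel. The measure of the section is a Borel function of the parameter, even when the measure varies in a Borel way [Ke, 16.1, 17.25].

Write $N_s$ for the cylinder determined by a string $s$. A set $A\subseteq\mathcal C$ is *thick* if it meets every non-small Borel set. If $A$ and its complement are both thick, then $A$ is not regular.

**Lemma 2.1.**

(a) *A nonempty family of Borel subsets of $\mathcal C^m$ that is closed under countable intersections has a least member modulo small sets.*

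(b) *If $B\subseteq\mathcal C$ is not regular, then it has a Borel preimage $A$ such that $A$ and $\mathcal C\setminus A$ are thick.*

*Proof.* (a) For measure, intersect a sequence of members whose measures tend to the infimum. For category, choose, for each basic open set in which some member is meager, one such member. Intersect these with any fixed member.

(b) Let $H_0$ and $H_1$ be Borel supersets of $B$ and $\mathcal C\setminus B$, each least modulo small sets. Since $B$ is not regular, $H=H_0\cap H_1$ is not small. By minimality, every non-small Borel subset of $H$ meets both $B$ and its complement.

For category, $H$ is comeager in some $N_t$; put $A=\{a:t^\frown a\in B\}$. For measure, pull $B$ back along a Borel isomorphism $\mathcal C\to H$ carrying $\lambda$ to its normalized restriction to $H$ [Ke, 17.41]. ∎

## 3. The labelling theorem

A sequence of Borel maps $f_n:\mathcal C\to\mathcal C$ is *nonsingular* if, for every $m$, the preimage of each small subset of $\mathcal C^m$ under $(f_0,\dots,f_{m-1})$ is small. The condition involves only finitely many coordinates at a time.

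**Theorem 3.1.** *Let $(\gamma_n)_{n<\omega}$ be Borel bijections of $\mathcal C$. There are Borel maps $c_n:\mathcal C\to\mathcal C$ such that, putting $d_n=c_n\circ\gamma_n$, both sequences*
$$\big(r\mapsto c_n(z\oplus r)\big)_{n<\omega}\qquad\text{and}\qquad\big(r\mapsto d_n(z\oplus r)\big)_{n<\omega}$$
*are nonsingular for every $z\in\mathcal C$.*

### Proof for category

We define Borel maps $c_n^k:\mathcal C\to2^{<\omega}$ and $d_n^k=c_n^k\circ\gamma_n$, starting with empty strings at $k=0$. Stage $k$ properly extends the strings with $n<k$ and leaves the others unchanged. For this stage, fix an enumeration $(w^j)_{j<\omega}$ of the $k$-tuples of nonempty binary strings.

Suppose $k$ is even. Call a string $s$ *$z$-decisive* if $|s|\ge k$ and the function
$$r\mapsto\big(c_n^k(z\oplus r)\big)_{n<k}\tag{1}$$
is constant on a comeager subset of $N_s$. This is a Borel condition on $(z,s)$. If $r$ has a shortest $z$-decisive initial segment $s$, and $r$ extends $s^\frown0^j1$, put
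$$c_n^{k+1}(z\oplus r)=c_n^k(z\oplus r)^\frown w_n^j\qquad(n<k).$$
In all other cases append $0$ to each of these strings.

If $k$ is odd, apply the same rule to the maps $d_n^k$, and put $c_n^{k+1}=d_n^{k+1}\circ\gamma_n^{-1}$. Finally let $c_n(x)=\bigcup_kc_n^k(x)$.

Fix $z$, $m$, a dense open $U\subseteq\mathcal C^m$ and a string $t$. Take an even $k\ge m,|t|$. The function (1) is Borel with countable range, so some extension of $t$ is $z$-decisive at stage $k$. Let $s$ be its shortest $z$-decisive initial segment. Then $s$ extends $t$, because $|s|\ge k\ge|t|$.

Let $(p_n)_{n<k}$ be the value of (1) on a comeager subset of $N_s$. Choose $j$ with $\prod_{n<m}N_{p_n{}^\frown w_n^j}\subseteq U$. Then $(c_n(z\oplus r))_{n<m}\in U$ for comeager many $r\in N_{s^\frown0^j1}$. Since $t$ was arbitrary, this holds for comeager many $r\in\mathcal C$. Hence the first sequence is nonsingular. The odd stages give the same for the second. ∎

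### A balancing lemma

Let $V_0,V_1$ be disjoint standard Borel spaces, and let $\pi_i:\mathcal C\to V_i$ be Borel. Think of $x\in\mathcal C$ as an edge with ends $\pi_0(x)$ and $\pi_1(x)$. Suppose each $v\in V_i$ carries an atomless Borel measure $m_v$ of mass at most $3$, concentrated on $\pi_i^{-1}(v)$, and that $v\mapsto m_v$ is Borel. Zero measures are allowed.

Given a Borel map $b:\mathcal C\to2$, say that the edge $x$ is *owned* by its end $\pi_{b(x)}(x)$. The *load* of $v\in V_i$ is
$$L_b(v)=m_v(\{b=i\})-m_v(\{b\ne i\})\in[-3,3].$$

**Lemma 3.2.** *For every $\varepsilon>0$ there is a Borel $b$ such that $L_b(v)\le L_b(w)+\varepsilon$ whenever $v$ owns an edge whose other end is $w$.*

*Proof.* Let $\delta=\varepsilon/2$. We define Borel ownership maps $b_t$, with loads $L_t$, and Borel *heights* $h_t:V_0\cup V_1\to\mathbb R$. Start with $b_0\equiv0$ and $h_0\equiv-3$. We maintain:

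(i) $h_t(v)\le L_t(v)+\delta$;

(ii) if $v$ owns an edge with other end $w$, then $h_t(v)\le h_t(w)+\delta$.

At time $t$ the vertices of $V_{t\bmod2}$ are *active*. For active $v$, let $D_v$ be the set of edges that $v$ owns and whose other end has strictly smaller height. The vertex $v$ acts as follows.

1. If $L_t(v)\le h_t(v)$, it does nothing.
2. If $L_t(v)-2m_v(D_v)>h_t(v)$, it hands every edge of $D_v$ to the other end and raises its own height by $\delta$.
3. Otherwise $\alpha=(L_t(v)-h_t(v))/2$ lies in $(0,m_v(D_v)]$, and $v$ hands over the edges in
$$\big\{x\in D_v:\ m_v(\{y\in D_v:y\le_{\rm lex}x\})\le\alpha\big\}.$$
This set has measure $\alpha$ because $m_v$ is atomless. So the new load of $v$ equals its height.

These rules are Borel. They do not conflict, since each edge has exactly one active end.

Condition (i) is preserved at active vertices by the rules. It is preserved at inactive vertices because their loads can only increase. For (ii), a transferred edge goes to the lower end. If $v$ raises its height, each edge it keeps has its other end at height at least $h_t(v)$. For every other edge, the owner's height is unchanged and the other height does not decrease.

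Heights are at most $3+\delta$, so each vertex has an eventually constant height $h(v)$. Once the heights of both its ends are constant, an edge changes owner at most once. Thus $b_t$ converges pointwise to a Borel map $b$, and $L_t(v)\to L_b(v)$ by dominated convergence.

After every sufficiently late turn of $v$, its load is at most $h(v)$. Together with (i), this gives $L_b(v)\le h(v)\le L_b(v)+\delta$. If $v$ finally owns an edge with other end $w$, then (ii) gives
$$L_b(v)\le h(v)\le h(w)+\delta\le L_b(w)+2\delta.\qquad∎$$

### Proof of Theorem 3.1 for measure

Let $\lambda_z$ be the image of $\lambda$ under $r\mapsto z\oplus r$. Fix a sequence $(n_k)_{k<\omega}$ in which every natural number occurs infinitely often.

We construct Borel maps $b_k:\mathcal C\to2$, and write $b_k^0=b_k$ and $b_k^1=b_k\circ\gamma_{n_k}$. The real $c_n(x)$ will list, in order, the bits $b_k^0(x)$ with $n_k=n$. Then $d_n(x)$ lists the corresponding bits $b_k^1(x)$.

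For $i<2$, $z\in\mathcal C$ and $s\in2^k$, define the *cell*
$$C^i(z,s)=\{z\oplus r:\ b_j^i(z\oplus r)=s(j)\text{ for all }j<k\}.$$
Let $\kappa_k^i(x)$ be the unique $(z,s)\in\mathcal C\times2^k$ with $x\in C^i(z,s)$. For $e<2$ put
$$\rho^i(z,s^\frown e)=\frac{\lambda_z(C^i(z,s^\frown e))}{\lambda_z(C^i(z,s))},$$
with value $1/2$ when the denominator is zero. Finally put
$$p_n^i(z,s)=\prod_{j<|s|,\ n_j=n}2\rho^i\big(z,s\restriction(j+1)\big).$$
For $|s|=k$, this depends only on $b_0,\dots,b_{k-1}$. We maintain, for all $n$ and $x$,
$$p_n^0\big(\kappa_k^0(x)\big)+p_n^1\big(\kappa_k^1(\gamma_n^{-1}x)\big)\le3-2^{-k}.\tag{2}$$
For $k=0$ both sides equal $2$. Since $\gamma_n$ is a bijection, (2) implies $p_n^i(z,s)\le3$ whenever $C^i(z,s)$ is nonempty.

*The inductive step.* Assume (2) at $k$, and let $n=n_k$. Let $V_0,V_1$ be disjoint copies of $\mathcal C\times2^k$, and put $\pi_0=\kappa_k^0$ and $\pi_1=\kappa_k^1\circ\gamma_n^{-1}$. For $v=(z,s)\in V_i$, let $m_v=0$ if $\lambda_z(C^i(z,s))=0$. Otherwise let
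$$m_v=\begin{cases}p_n^0(z,s)\cdot\lambda_z\big(\,\cdot\mid C^0(z,s)\big)&\text{if }i=0,\\[2pt] p_n^1(z,s)\cdot(\gamma_n)_*\,\lambda_z\big(\,\cdot\mid C^1(z,s)\big)&\text{if }i=1.\end{cases}$$
These measures satisfy the hypotheses of Lemma 3.2. Apply it with $\varepsilon=2^{-k-1}$ to obtain $b_k$, with load function $L$.

If the cell of $v=(z,s)\in V_i$ has positive measure, then $m_v(\{b_k=e\})=p_n^i(z,s)\,\rho^i(z,s^\frown e)$. Therefore
$$p_n^i(z,s^\frown i)=p_n^i(z,s)+L(v),\qquad p_n^i\big(z,s^\frown(1-i)\big)=p_n^i(z,s)-L(v).$$
These identities also hold for null cells, where $L(v)=0$.

Fix $x$ and let $e=b_k(x)$. The pairs $\kappa_{k+1}^0(x)$ and $\kappa_{k+1}^1(\gamma_n^{-1}x)$ arise by appending $e$ to the strings in $\pi_0(x)$ and $\pi_1(x)$. So the left side of (2) changes by
$$L(\pi_e(x))-L(\pi_{1-e}(x))\le2^{-k-1}.$$
For indices other than $n_k$ it does not change. This proves (2) at $k+1$.

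*Nonsingularity.* Fix $i$, $z$ and $m$, and let $J=\{j:n_j<m\}$. Let $\nu$ be the distribution of $(b_j^i)_{j<\omega}$ under $\lambda_z$. Then
$$\nu(N_s)=\prod_{j<|s|}\rho^i\big(z,s\restriction(j+1)\big).$$
Define a probability measure $\nu'$ by replacing each factor with $j\in J$ by $1/2$. Under $\nu'$, the bits indexed by $J$ are independent and fair. If $\nu(N_s)>0$, then the cell $C^i(z,s)$ is nonempty, so
$$\nu(N_s)=\nu'(N_s)\prod_{n<m}p_n^i(z,s)\le3^m\,\nu'(N_s).$$
Hence $\nu\le3^m\nu'$. So under $\lambda_z$, the distributions of $(c_n)_{n<m}$ and of $(d_n)_{n<m}$ are both bounded by $3^m\lambda^m$. ∎

## 4. Proofs of Theorems 1 and 2

A *selector* for a thick set $A$ is a function that assigns to each code of a non-small Borel set $B$ an element of $A\cap B$.

**Lemma 4.1.** *Let $(f_n)$ be nonsingular and let $A$ be thick. Assume either $\mathrm{DC}_{\mathbb R}$ or that $A$ has a selector. Then $\bigcap_nf_n^{-1}(A)$ is thick.*

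*Proof.* Let $K$ be a non-small Borel set, and write $F_m=(f_0,\dots,f_{m-1})$. Give $K$ an auxiliary Polish topology, with the same Borel sets, in which all $f_n$ are continuous [Ke, §13]. Fix a complete metric and an enumerated base $\mathcal B$ for this topology, with $K\in\mathcal B$. Smallness keeps its original meaning.

For $U\in\mathcal B$ and $m<\omega$, use Lemma 2.1(a) to choose a Borel set $D_{U,m}\subseteq\mathcal C^m$, least modulo small sets, such that $F_m(r)\in D_{U,m}$ for almost all $r\in U$. We may assume
$$D_{U,m}\subseteq\overline{F_m[U]}.\tag{3}$$

*Claim.* For almost all $\vec a\in D_{U,m}$ there is $V\in\mathcal B$ with $\overline V\subseteq U$ and $\operatorname{diam}V\le2^{-m}$ such that the section $(D_{V,m+1})_{\vec a}$ is not small.

Let $D'$ be the Borel set of all $\vec a\in\mathcal C^m$ for which such a $V$ exists. Take any $V\in\mathcal B$ with $\overline V\subseteq U$ and $\operatorname{diam}V\le2^{-m}$. The set $\{(\vec a,a)\in D_{V,m+1}:\vec a\notin D'\}$ is small by Fubini, so its preimage under $F_{m+1}$ is small. Hence $F_m(r)\in D'$ for almost all $r\in V$. These countably many sets $V$ cover $U$. By minimality, $D_{U,m}\setminus D'$ is small, which proves the claim.

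Let $Z_m$ be the union over $U\in\mathcal B$ of the exceptional sets in the claim. It is Borel and small. Define Borel sets
$$G_m=\{\vec a\in\mathcal C^m:\ (Z_l)_{\vec a}\text{ is small in }\mathcal C^{l-m}\text{ for all }l\ge m\}.$$
Then $G_m\cap Z_m=\emptyset$, and $G_0$ contains the empty sequence. By Fubini, if $\vec a\in G_m$ then $\vec a^\frown a\in G_{m+1}$ for almost all $a$.

We construct $U_m\in\mathcal B$ and $a_m\in A$ so that
$$\vec a=(a_0,\dots,a_{m-1})\in G_m\cap D_{U_m,m}.$$
Start with $U_0=K$, which works because $K$ is not small. Given $\vec a$ and $U_m$, we have $\vec a\notin Z_m$, so we can let $U_{m+1}$ be the first $V$ supplied by the claim. The Borel set $(G_{m+1}\cap D_{U_{m+1},m+1})_{\vec a}$ is not small. Choose $a_m\in A$ in it.

These choices can be made by $\mathrm{DC}_{\mathbb R}$. Alternatively, fix codes for the countably many sets $G_m\cap D_{U,m}$. They give canonical codes for all sections, to which the selector applies.

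By (3) the sets $U_m$ are nonempty, so they shrink to a point $r\in K$. Also by (3), $a_n\in\overline{f_n[U_m]}$ for all $m>n$. Continuity gives $f_n(r)=a_n\in A$ for every $n$. ∎

**Proposition 4.2.** *Suppose $A$ and $\mathcal C\setminus A$ are thick. Assume either $\mathrm{DC}_{\mathbb R}$ or that both sets have selectors. For every countable analytic equivalence relation $E$ on $\mathcal C$, there is an $E$-invariant $S$ such that $S_z$ and its complement are thick for every $z$.*

*Proof.* By Lusin's theorem [Ke, 35.13], $E$ is contained in a Borel relation $B$ with countable vertical sections. The relation $B\cap B^{-1}$ generates a countable Borel equivalence relation containing $E$. By the Feldman–Moore theorem [FM], the latter is the orbit relation of a countable group $\{\gamma_n:n<\omega\}$ of Borel bijections.

Take $c_n$ from Theorem 3.1, and put
$$P=\{x:\forall n\ c_n(x)\in A\},\qquad Q=\{y:\forall n\ c_n(\gamma_ny)\notin A\}.$$
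By Lemma 4.1, $P_z$ and $Q_z$ are thick for every $z$. Let
$$S=\bigcup_j\gamma_j^{-1}(P)=\bigcup_j\bigcap_n(c_n\circ\gamma_j)^{-1}(A).$$
This set contains $P$. It is invariant under the group, hence under $E$. If $y\in S$, then $\gamma_jy\in P$ for some $j$. In particular $c_j(\gamma_jy)\in A$, so $y\notin Q$. Thus $S$ is disjoint from $Q$. ∎

Theorem 2 follows from Lemma 2.1(b), Proposition 4.2 and the displayed formula for $S$. By Fubini, a regular set has a regular section, so Theorem 1 follows for measurability and the Baire property.

The remaining case is a variant of the argument in [HHS].

**Proposition 4.3.** *Let $E$ be any analytic equivalence relation on $\mathcal C$. If $E$ has uncountably many countable classes, then the perfect set property for $E$-invariant sets implies it for all sets. Otherwise, all $E$-invariant sets have the perfect set property outright.*

*Proof.* In the first case, assume the property for invariant sets. Then the union of the countable classes contains a Cantor set $P$. By Kuratowski–Ulam, $E$ is meager in $P^2$. Mycielski's theorem [Ke, 19.1] gives a Cantor set $Q\subseteq P$ of pairwise inequivalent points.

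Since $Q$ is homeomorphic to $\mathcal C$, it suffices to consider an uncountable $A\subseteq Q$. Its saturation $[A]_E$ contains a perfect set $H$. Then $[H]_E\cap Q$ is an analytic subset of $A$. It is uncountable, since the countable classes of its points cover $H$. So it contains a perfect set.

In the second case, every uncountable invariant set contains an uncountable class. This class is analytic and so contains a perfect set. ∎

## 5. Measure and category under TD

To apply Proposition 4.2 without $\mathrm{DC}_{\mathbb R}$, we show that TD provides selectors.

A *slalom* is a sequence $\varphi$ of sets $\varphi(n)\subseteq\omega$ with $|\varphi(n)|\le2^n$. It *captures* $f\in\omega^\omega$ if $f(n)\in\varphi(n)$ for all but finitely many $n$. We first need a standard tree construction. As usual, $x'$ is the Turing jump of $x$.

**Lemma 5.1.** *For every $z$ there are reals $x_u\ge_Tz$ $(u\in\mathcal C)$ and slaloms $\varphi_e$ $(e<\omega)$ such that:*

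(a) *$u\le_Tx_u'$;*

(b) *every $f\in\omega^\omega$ computable from some $x_u$ is captured by some $\varphi_e$;*

(c) *if $u\ne v$, every real computable from both $x_u$ and $x_v$ is computable from $z$.*

*Proof.* We build strings $\sigma_t$ $(t\in2^{<\omega})$ level by level, computably in $z'$. In $\Phi_e^{z\oplus\sigma}$ the whole oracle $z$ is available.

Begin level $0$ with the empty string. Begin each later level by setting $\sigma_{t^\frown i}=\sigma_t{}^\frown i$. At level $n$, extend the strings finitely many times, to meet the following requirements for all $e,e'\le n$.

- For each $t\in2^n$: if some extension of $\sigma_t$ makes $\Phi_e(n)$ converge, then $\Phi_e^{z\oplus\sigma_t}(n)$ converges.
- For distinct $t,t'\in2^n$: if some extensions of $\sigma_t$ and $\sigma_{t'}$ make $\Phi_e$ and $\Phi_{e'}$, respectively, converge to different values on a common input, then $\sigma_t$ and $\sigma_{t'}$ already do so.

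Each requirement asks one $\Sigma^0_1(z)$ question, and once met it stays met. Put $x_u=z\oplus\bigcup_n\sigma_{u\restriction n}$. Then $u\le_Tz'\oplus x_u\le_Tx_u'$, which is (a).

Let $\varphi_e(n)$ be the set of convergent values $\Phi_e^{z\oplus\sigma_t}(n)$ for $t\in2^n$. The first requirement gives (b).

For (c), suppose $\Phi_e^{x_u}=\Phi_{e'}^{x_v}=a$. Take $n\ge e,e'$ with $u\restriction n\ne v\restriction n$. By the second requirement, every convergent computation $\Phi_e^{z\oplus\tau}(j)$ with $\tau\supseteq\sigma_{u\restriction n}$ has value $a(j)$. Searching for such a computation computes $a$ from $z$. ∎

We next define when $f\in\omega^\omega$ is a *certificate* for a Borel set $B\subseteq\mathcal C$.

*For measure:* each $f(n)$ codes a clopen set $C_n$ with $\lambda(C_n)\le4^{-n}$, and $\mathcal C\setminus\bigcup_nC_n$ is a non-null subset of $B$.

*For category:* a *pattern* is a function from a nonempty finite interval of $\omega$ to $2$. An *$n$-list* is a set of $2^n$ patterns with pairwise disjoint domains contained in $[n,\infty)$. We require that each $f(n)$ codes an $n$-list. We also require a string $t$ such that $B$ contains every $a\in N_t$ that extends a pattern of $f(n)$ for infinitely many $n$.

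The combinatorics in the next lemma is due to Bartoszyński and to Raisonnier and Stern; see [BJ, §2.3].

**Lemma 5.2.**

(a) *There is a function assigning to each code of a non-small Borel set a certificate for that set.*

(b) *From each slalom $\varphi$ one can define a countable family $\mathcal H_\varphi$ of non-small Borel sets, such that every Borel set with a certificate captured by $\varphi$ includes a member of $\mathcal H_\varphi$.*

*Proof.* (a) We first show that a non-small Borel set $B$ has a certificate.

For measure, take a closed non-null subset of $B$. Write its complement $U$ as an increasing union of clopen sets $U_n$ with $\lambda(U\setminus U_n)\le4^{-n-1}$. Put $C_0=U_0$ and $C_{n+1}=U_{n+1}\setminus U_n$.

For category, take $t$ and decreasing dense open sets $U_n$ with $N_t\cap\bigcap_nU_n\subseteq B$. For all $n$ and $l$ there is a nonempty string $w$ such that $N_{s^\frown w}\subseteq U_n$ for every $s\in2^l$. Using this $2^n$ times gives an $n$-list each of whose patterns guarantees membership in $U_n$. These lists form a certificate.

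Non-smallness of a coded Borel set is absolute, and being a certificate is $\Pi^1_1$ in the code. So to a code $p$ we can assign the least certificate in the canonical well-order of $L[p]$.

(b) For measure, let $W_n$ be the union of the clopen sets coded in $\varphi(n)$ that have measure at most $4^{-n}$. Then $\lambda(W_n)\le2^{-n}$. Let $\mathcal H_\varphi$ consist of the non-null sets $C\setminus\bigcup_{n\ge m}W_n$ with $C$ clopen and $m<\omega$. Given a captured certificate $(C_n)$, the choice $C=\mathcal C\setminus\bigcup_{n<m}C_n$ works for all large $m$.

For category, let $W_n$ be the set of reals that extend a pattern from every $n$-list coded in $\varphi(n)$. This set is nonempty, by the following procedure. Among all patterns in these lists, choose one whose domain ends first. Discard its list, and delete from the other lists every pattern whose domain meets the chosen domain. Each list loses at most one pattern, since every deleted domain contains the right endpoint of the chosen one. Repeat. There are at most $2^n$ lists, so we obtain one pattern from each, with disjoint domains.

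Thus $W_n$ is a nonempty clopen set depending only on coordinates $\ge n$. Hence $W=\bigcap_m\bigcup_{n\ge m}W_n$ is comeager. The family $\mathcal H_\varphi=\{N_t\cap W:t\in2^{<\omega}\}$ works. ∎

**Proposition 5.3** (TD). *Let $R\subseteq\mathcal C\times\mathcal C$ have thick domain. There is $z$ such that, whenever $f$ is a certificate for a Borel set $B$, some $(a,b)\in R$ satisfies $a\in B$ and $a\oplus b\le_T(z\oplus f)'$. Consequently, every thick set has a selector.*

*Proof.* Call $x$ *good* if, for every Borel $B$ with a certificate computable from $x$, there is $(a,b)\in R$ with $a\in B$ and $a\oplus b\le_Tx'$. Goodness is Turing invariant.

Given any real $z_0$, take $x_u$ and $\varphi_e$ from Lemma 5.1 for $z_0$. By $\mathrm{CC}_{\mathbb R}$, choose for each $H\in\bigcup_e\mathcal H_{\varphi_e}$ a pair in $R\cap(H\times\mathcal C)$. Let $u$ compute all these pairs. Then $x_u\ge_Tz_0$ is good, by Lemmas 5.1(a), 5.1(b) and 5.2(b).

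So the good reals meet every cone. By TD they contain a cone, and its base is the required $z$.

For a thick set $A$, apply this to $R=A\times\mathcal C$. Given a code of a non-small Borel set $B$, obtain $f$ from Lemma 5.2(a). Select $\Phi_e^{(z\oplus f)'}$ for the least $e$ such that this is an element of $A\cap B$. ∎

**Proof of Theorem 3(1).** Suppose some set is not regular. Lemma 2.1 gives a thick set with thick complement, and both have selectors by Proposition 5.3. Proposition 4.2 gives a Turing invariant set $S$ such that every $S_z$ is nonempty and has nonempty complement. Since $z\oplus r\ge_Tz$, both $S$ and its complement meet every cone. This contradicts TD. ∎

## 6. Perfect sets and uniformization under TD

Assume TD. By Theorem 3(1), all subsets of $\mathcal C$, and hence of $\omega^\omega$, have the Baire property.

A *model* will mean a countable transitive model of a fixed finite fragment of ZFC large enough for the forcing arguments below. Every real $z$ belongs to a model, by reflection in $L[z]$. A *collapse extension* of a model $M$ is an extension $M[y]$, where $y\in(M\cap\mathcal C)^\omega$ is generic over $M$ for the poset $(M\cap\mathcal C)^{<\omega}$. Such a $y$ enumerates the reals of $M$.

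**Lemma 6.1.** *Let $M$ be a model and $R\subseteq\mathcal C\times\mathcal C$. Suppose every collapse extension of $M$ contains a member of $R$. Then there is an analytic $R'\subseteq R$ with the following property. Whenever closed sets $F_j$ $(j<\omega)$ cover $\operatorname{dom}R'$, there are $j$ and a binary tree $T\in M$ such that $[T]\subseteq F_j$ and $[T]\cap\operatorname{dom}R\ne\emptyset$.*

*Proof.* Give $M\cap\mathcal C$ the discrete topology. Then $(M\cap\mathcal C)^\omega$ is homeomorphic to $\omega^\omega$, and the generic points form a dense $G_\delta$ set.

There are countably many names for reals in $M$. So for some pair of them, $\dot a$ and $\dot b$, the set of generic $y$ with $(\dot a^y,\dot b^y)\in R$ is nonmeager. By the Baire property it contains a nonmeager $G_\delta$ set $G$. Evaluation of names is continuous on the generic points, so
$$R'=\{(\dot a^y,\dot b^y):y\in G\}$$
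is analytic.

Given the sets $F_j$, find $j$ and a condition $q$ such that $G_j=\{y\in G:\dot a^y\in F_j\}$ is comeager in $N_q$. Let
$$T=\{s\in2^{<\omega}:\text{some extension of }q\text{ forces }s\subseteq\dot a\}\in M.$$
Every $s\in T$ is an initial segment of $\dot a^y$ for some $y\in G_j$. Since $F_j$ is closed, $[T]\subseteq F_j$. For any $y\in G_j\cap N_q$, we have $\dot a^y\in[T]\cap\operatorname{dom}R$. ∎

**Proof of Theorem 3(2).** Let $A$ be uncountable. Following Sami, consider the Turing invariant set
$$X=\{x:\exists a\in A\ (a\le_Tx'\text{ and }a\not\le_Tx)\}.$$
Given $z_0$, choose $a\in A$ not computable from $z_0$. Apply Lemma 5.1 to $z_0$, with $u=0^\frown a$ and $v=1^\frown a$. Both $x_u'$ and $x_v'$ compute $a$, while at least one of $x_u,x_v$ does not. Thus $X$ meets every cone. By TD it contains the cone above some $z$.

Take a model $M$ containing $z$. In a collapse extension $M[y]$, the real $x=\bigoplus_ny(n)$ computes every real of $M$. Hence $x\in X$, and so $M[y]$ contains an element of $A\setminus M$.

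Apply Lemma 6.1 to $R=(A\setminus M)\times\mathcal C$. Suppose $\operatorname{dom}R'$ is countable. Covering it by singletons gives a binary tree in $M$ whose unique branch lies outside $M$. This is impossible, since the unique branch of a binary tree is computable from the tree. So $\operatorname{dom}R'$ is an uncountable analytic subset of $A$, and it contains a perfect set. ∎

**Proof of Theorem 3(3).** Let $R$ have domain $\mathcal C$. Take $z$ from Proposition 5.3 for category, and a model $M$ containing $z$. For a string $t$, let $B_t$ be the set of reals in $N_t$ that are Cohen generic over $M$.

Every collapse extension of $M$ contains an enumeration of the dense open sets coded in $M$. By the construction in Lemma 5.2(a), it therefore contains a certificate for $B_t$. By the choice of $z$, it contains a member of $R_t=R\cap(B_t\times\mathcal C)$.

Let $R_t'\subseteq R_t$ be given by Lemma 6.1. Its domain is nonmeager. Otherwise, covering the domain by closed nowhere dense sets would give a tree $T\in M$ such that $[T]$ is nowhere dense and contains a Cohen real over $M$.

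Use $\mathrm{CC}_{\mathbb R}$ to choose such an $R_t'$ for every $t$. Their union is an analytic subset of $R$. Its domain is nonmeager in every cylinder, hence comeager. The Jankov–von Neumann theorem [Ke, 18.1] gives a Baire measurable uniformization of this union. That function is continuous on a dense $G_\delta$ set [Ke, 8.38]. ∎
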